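\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[SHARP LOWER BOUNDS FOR GEODESIC RESTRICTIONS]{SHARP LOWER BOUNDS FOR GEODESIC RESTRICTIONS OF EIGENFUNCTIONS ON COMPACT HYPERBOLIC SURFACES}
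\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on almost every compact hyperbolic surface, the $L^2$ norm of every normalized eigenfunction on every unit geodesic segment is bounded below by one positive constant. More precisely, outside a set of Hausdorff dimension zero in Teichm\"uller space, the only geodesics without a uniform lower bound are the mirrors, on which infinitely many eigenfunctions vanish. On an arbitrary compact hyperbolic surface the same dichotomy holds outside a set of geodesics of Hausdorff dimension zero. No arithmetic assumption is made and no subsequence is discarded. The proof converts small Dirichlet data into almost invariance under a random perturbation of the geodesic flow. We rule this out using the theorem of Dyatlov and Jin \cite{DJ}, the product theorem of de Saxc\'e \cite{dS}, and a non-concentration estimate for jets of matrix products.
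\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a compact Riemannian manifold, and let $e_\lambda$ satisfy
\[-\Delta e_\lambda=\lambda^2e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1.\]
Write $\Pi$ for the set of geodesic segments of length one. By Burq, G\'erard and Tzvetkov \cite{BGT} and Chen and Sogge \cite{CS} (see also Reznikov \cite{Rez}), the quantity $\sup_{\gamma\in\Pi}\|e_\lambda\|_{L^2(\gamma)}$ is $O(\lambda^{1/4})$ in dimension two and $O(\lambda^{1/2})$ in dimension three. In constant negative curvature these bounds were improved by powers of $\log\lambda$ by Blair and Sogge \cite{BS}, Xi and Zhang \cite{XZ}, Blair \cite{Bl} and Zhang \cite{Z}.

Behind these works is the expectation that, in negative curvature, an eigenfunction has essentially the same size on a geodesic as on the whole manifold. By the local Weyl law, the mean of $\|e_\lambda\|^2_{L^2(\gamma)}$ over the spectrum is $|\gamma|/{\rm vol}(M)$. The quantum ergodic restriction theorems of Toth and Zelditch \cite{TZ} and Dyatlov and Zworski \cite{DZ} give, on curves in surfaces satisfying an asymmetry condition,
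\begin{equation}\label{lower}
\|e_\lambda\|_{L^2(\gamma)}\ge c>0
\end{equation}
along a subsequence of density one.

Much less is known about \eqref{lower} for all eigenfunctions. Bourgain and Rudnick \cite{BR} proved it for curved arcs in the flat square torus; see \cite{WX} for recent work on integrable systems. Ghosh, Reznikov and Sarnak \cite{GRS} proved it for even Hecke--Maass forms on long segments of the symmetry axis of the modular surface. On negatively curved surfaces, Galkowski and Zelditch \cite{GZ} obtained a uniform lower bound for the full Cauchy data $\|e_\lambda\|_{L^2(\gamma)}+\lambda^{-1}\|\partial_\nu e_\lambda\|_{L^2(\gamma)}$. To remove the normal derivative one must show that the waves arriving at $\gamma$ from its two sides do not cancel. This does not follow even from equidistribution in phase space, and sometimes they do cancel.

Indeed, let $M=\Gamma\backslash\HH$ be a compact hyperbolic surface, always connected and oriented. Call a geodesic of $\HH$, or its projection to $M$, a \emph{mirror} if $\Gamma$ and the reflection in this geodesic generate a discrete group. The functions that transform under this group by the orientation character form an infinite dimensional $\Delta$-invariant subspace of $L^2(M)$. So infinitely many eigenfunctions vanish on a mirror. (The preprint \cite{pre} announces lower bounds on arbitrary smooth curves. Mirrors show that some hypothesis is indispensable, and we make no use of that work.)

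The purpose of this paper is to prove that mirrors are the only obstruction to \eqref{lower}, apart from an exceptional set of dimension zero. Let $\mathcal T$ be the Teichm\"uller space of genus $\mathsf g\ge2$. It has dimension $6\mathsf g-6$.

\begin{theorem}\label{thm1}
There is a set $\mathcal E\subset\mathcal T$ of Hausdorff dimension zero such that the following holds for $M\in\mathcal T\setminus\mathcal E$. If $\gamma\subset M$ is a geodesic segment of positive length which does not lie on a mirror, then there is $c=c(M,\gamma)>0$ such that every eigenfunction satisfies
\begin{equation}\label{key}
\|e_\lambda\|_{L^2(\gamma)}\ge c\,\|e_\lambda\|_{L^2(M)}.
\end{equation}
Moreover, if $M$ has no mirror, then there is $c=c(M)>0$ such that
\begin{equation}\label{uniform}
\inf_{\gamma\in\Pi}\Big(\int_\gamma|e_\lambda|^2\,ds\Big)^{\frac12}\ge c\,\|e_\lambda\|_{L^2(M)}.
\end{equation}
\end{theorem}

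The deformation space of a cocompact group containing a reflection has half the dimension of that of its orientation preserving subgroup. So the surfaces with a mirror lie on countably many submanifolds of dimension at most $3\mathsf g-3$, and \eqref{uniform} holds on almost every surface. Our second theorem has no exceptional surfaces.

\begin{theorem}\label{thm2}
Let $M$ be any compact hyperbolic surface. Outside a subset of Hausdorff dimension zero of the two-dimensional space of geodesics, every geodesic either is a mirror or satisfies \eqref{key} on each of its segments.
\end{theorem}

By the local Weyl law, the constant in \eqref{key} cannot be replaced by a function tending to infinity.

Let us describe the proof. If $e_\lambda$ is small on $\gamma$, then it is almost odd under the reflection in $\gamma$, microlocally on the geodesics crossing $\gamma$. Together with $\Gamma$ this produces a dense pseudogroup of approximate symmetries. One would like to contradict this by a local spectral gap, as in Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}. Their theorem assumes algebraic matrix entries, and the corresponding statement for generic entries is open. We get around this by using that $e_\lambda$ is also invariant under the geodesic flow for logarithmic times. We alternate the flow with random symmetries. A three lines argument shows that this process damps $e_\lambda$ by at most $\lambda^{-o(1)}$. On the other hand, the matrix products along its paths are uniformly hyperbolic, so their Taylor coefficients with respect to $(M,\gamma)$ record the random choices one scale after another. For all but very few parameters this gives the non-concentration needed in the method of Bourgain and Gamburd \cite{BG}, and hence damping by a power of $\lambda$.

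The three lines argument is modelled on the proof of the multivariate Golden--Thompson inequality in \cite{SBT}. The use of high derivatives in a parameter to obtain small exceptional sets goes back to Hochman \cite{Ho}; see Solomyak and Takahashi \cite{ST} for M\"obius maps.

\begin{remark}
The proof treats even and odd symmetry alike, so for large $\lambda$ both theorems also hold for $\lambda^{-1}\partial_\nu e_\lambda$. We expect the exceptional sets to be empty, but we cannot prove this. The method does not improve the upper bounds quoted above.
\end{remark}

\section{Preliminaries}
We identify $G=PSL_2(\R)$ with the unit cotangent bundle of $\HH$, and write $\fg$ for its Lie algebra. The geodesic flow is $g\mapsto ga_t$, where $a_t={\rm diag}(e^{t/2},e^{-t/2})$, and $\cG=G/\{a_t\}$ is the space of oriented geodesics. All isometries of $\HH$ act on $G$ and $\cG$. We use a left invariant metric on $G$, and the Haar measure $dg$ for which our quotients $\Gamma\backslash G$ have volume one. The Casimir operator $\mathcal C$ is normalized to agree with $\Delta$ on functions on $\HH$.

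Let $\pi$ be the surface group of genus $\mathsf g$, and represent the points of $\mathcal T$ by a real analytic family of homomorphisms $\pi\to G$. Put
\[\mathcal P=\mathcal T\times\cG,\qquad d=\dim\mathcal P,\qquad \Lambda=\pi*\{1,\sigma\}.\]
Each $p\in\mathcal P$ defines a homomorphism $w\mapsto w_p$ from $\Lambda$ to ${\rm Isom}(\HH)$, in which $\sigma_p$ is the reflection in the chosen geodesic. Let $\ker p$ be its kernel, let $\Gamma_p$ be the image of $\pi$, and let $X_p=\Gamma_p\backslash G$. The words with an even number of letters $\sigma$ form the subgroup $\Lambda^+$ generated by $\pi$ and $\sigma\pi\sigma$.

Call $p$ \emph{rigid} if it is an isolated point of $\{p':\ker p'\supset\ker p\}$. By Hilbert's basis theorem each such set is defined by finitely many relations $w_{p'}=1$. Hence there are only countably many rigid points. Call $p$ \emph{regular} if it is not rigid and its geodesic is not a mirror.

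We use the semiclassical calculus \cite{Zw} with parameter $1/\lambda$ and an isometry invariant, properly supported quantization $\Op$. Functions on $G$ are extended homogeneously and cut off near the unit cosphere bundle. Eigenfunctions on $M$ are lifted to $\HH$. For an open set $V\subset\cG$, we say that $u_j\to0$ \emph{on $V$} if $\|\Op(f)u_j\|_{L^2}\to0$ for all $f\in C_0^\infty(G)$ supported over $V$.

Let $\Omega\subset\cG$ be open and nonempty. An \emph{$\Omega$-symmetric sequence at $p$} consists of parameters $p_j\to p$, all with the same component in $\mathcal T$, and normalized eigenfunctions $e_j$ on this surface. We require that $\lambda_j\to\infty$, that $e_j$ has a semiclassical measure $\mu$, and that for a fixed sign
\[e_j\circ\sigma_{p_j}\pm e_j\to0\quad\text{on }\Omega.\]

\begin{lemma}\label{reflect}
Let $\gamma_j\to\gamma$ be geodesic segments in $\HH$, with $|\gamma|>0$. If $\lambda_j\to\infty$ and $\|e_j\|_{L^2(\gamma_j)}\to0$, then a subsequence is $\Omega$-symmetric, where $\Omega$ is the set of geodesics crossing the interior of $\gamma$ transversally.
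\end{lemma}
\begin{proof}
The solution $u_j=e_j+e_j\circ\sigma_{p_j}$ has Cauchy data $(2e_j,0)$ on $\gamma_j$. After applying isometries tending to the identity, its Cauchy data tend to zero in $L^2$ on compact subsegments of the interior of $\gamma$. We now use the standard Rellich argument (see \cite{GZ}). Let $\mu'$ be a defect measure of $u_j$, and let $f\in C_0^\infty(G)$ be supported near a transversal vector over $\gamma$. In Fermi coordinates $f$ is the restriction of a symbol of degree one in the normal frequency. Apply Green's formula to the commutator of its quantization with $\Delta$ on one side of $\gamma$. The boundary terms are bounded quadratic expressions in the Cauchy data. So the derivative of $f$ along the flow has $\mu'$-integral zero on that side. We can choose this derivative nonpositive on that side and negative at a point of a given crossing geodesic. Since $\mu'$ is flow invariant, it vanishes over $\Omega$.
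\end{proof}

Write $w\in\Lambda$ as a reduced word and apply its letters to $\ell\in\cG$ from right to left, using the parameter $p$. We say that $w$ is \emph{admissible} at $\ell$ if every letter $\sigma$ is applied to a geodesic in $\Omega\cup\sigma_p\Omega$. This condition is open in $(p,\ell)$. The set $\Omega_w$ of such $\ell$ satisfies
\[\Omega_{w^{-1}}=w_p\Omega_w,\qquad \Omega_{w'w}\supset\Omega_w\cap w_p^{-1}\Omega_{w'}.\]
By induction on the length of $w$, every $\Omega$-symmetric sequence at $p$ satisfies
\begin{equation}\label{sym}
e_j\circ w_{p_j}-e_j\to0\quad\text{on }\Omega_w,\qquad w\in\Lambda^+.
\end{equation}

Next we need a version of the microlocal lift which is valid for logarithmic times.

\begin{lemma}\label{lift}
There is $a_*>0$ with the following property. To the solutions of $\Delta u+\lambda^2u=0$ on $\HH$ whose $L^2$ norms on unit balls are $O(1)$, one can associate linearly smooth Hilbert space valued functions $\Psi u$ on $G$ such that
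\[\Psi(u\circ h)(g)=\Psi u(hg)\ \ (h\in G),\qquad(\mathcal C+\lambda^2)\Psi u=0,\qquad|\nabla\Psi u|=O(\lambda^{5/4}).\]
Moreover, for each $f\in C_0^\infty(G)$, uniformly for $|t|\le a_*\log\lambda$,
\begin{equation}\label{egorov}
\int_Gf(ga_t)|\Psi u(g)|^2\,dg=\langle\Op(f)u,u\rangle+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Let $b$ be a real bump function on $G$ at scale $\lambda^{-1/10}$ about the identity, with $\int b^2dg=1$. Put $\Psi u(g)=\Op(b)(u\circ g)\in L^2(\HH)$. The first three properties are immediate, since $b=O(\lambda^{3/20})$. The calculus in the class $S_{1/10}$ gives $\Op(b)^*\Op(b)=\Op(b^2)+O(\lambda^{-1/2})$ near the cosphere bundle. Conjugate by $g$ and integrate against $f$. This proves \eqref{egorov} for $t=0$, with error $O(\lambda^{-1/10}\|f\|_{C^k})$ when $f$ is supported in a unit ball, for some fixed $k$. Also $\langle[\Delta,\Op(f)]u,u\rangle=0$, so the derivative of $f$ along the flow has matrix element $O(\lambda^{-1}\|f\|_{C^k})$. Apply both facts to the translates $f(\cdot\,a_t)$, using a partition of unity. The total error is $O(\lambda^{-1/10}e^{C|t|})$.
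\end{proof}

Let $A$ be the algebra of real Taylor polynomials in $d$ variables, truncated above order $J$, and let $\fm$ be its maximal ideal. In an analytic chart of $\mathcal P$, each $w\in\Lambda^+$ has a jet $\jet_pw$ in the Lie group $G_A=SL_2(A)/\{\pm1\}$. The kernel of $G_A\to G$ is $G_A^1=\exp(\fg\otimes\fm)$. The next lemma, proved in Section 4, says that admissible words have arbitrary jets.

\begin{lemma}\label{dense}
Let $p$ be regular and $J\ge0$. There is a nonempty open set $V\subset\cG$ such that the closure of
\[\{\jet_pw:\ w\in\Lambda^+,\ V\subset\Omega_w\}\]
contains $G_A^1$ and a neighbourhood of the identity in $G_A$.
\end{lemma}

\begin{lemma}\label{liouville}
The semiclassical measure of an $\Omega$-symmetric sequence at a regular point satisfies $\mu\ge\eta\,dg$ for some $\eta>0$.
\end{lemma}
\begin{proof}
By \eqref{sym} and Lemma \ref{dense} with $J=0$, the lift of $\mu$ agrees over $V$ with its left translates by all elements near the identity. So it is a multiple of $dg$ on a small ball. This multiple is positive, because every semiclassical measure on a compact hyperbolic surface has full support \cite{DJ}. The absolutely continuous part of $\mu$ is flow invariant, so its density is constant by ergodicity.
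\end{proof}

\section{Proof of the main theorems}
Both theorems follow from a covering statement.

\begin{proposition}\label{cover}
Let $p_*$ be regular, let $\Omega\subset\cG$ be open and nonempty, and let $0<\eta\le1$. Then $p_*$ has an open neighbourhood $\cU$ with the following property. For every $s>0$ there are sets $E_l$, each a union of $N_l$ balls of radius $r_l$, such that $\sum_lN_lr_l^s<\infty$ and such that every $\Omega$-symmetric sequence at a point of $\cU$ with $\mu\ge\eta\,dg$ satisfies
\[p_j\in E_l\quad\text{whenever $j$ is large and }2^l\le\lambda_j<2^{l+1}.\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $\Omega$ run through a countable basis and $\eta$ through the numbers $1/k$. For each choice, cover the regular points by countably many of the sets $\cU$. If a sequence as in Proposition \ref{cover} exists, then its surface lies in the projections of infinitely many $E_l$. If also $p_j=p$ for all $j$, then $p$ lies in infinitely many $E_l$. Both conditions define sets of $s$-dimensional Hausdorff measure zero, and $s$ is arbitrary. Now use Lemma \ref{liouville} and add the countably many rigid points. We find that the surfaces carrying a symmetric sequence at a non-mirror point form a set $\mathcal E$ of dimension zero. So do the non-mirror points $p$ carrying a symmetric sequence with $p_j=p$.

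Suppose that \eqref{key} or \eqref{uniform} fails. Then $\|e_j\|_{L^2(\gamma_j)}\to0$ for some normalized eigenfunctions and some segments $\gamma_j\to\gamma$, where $\gamma$ is not on a mirror. In the first case $\gamma_j=\gamma$. If the $\lambda_j$ are unbounded, Lemma \ref{reflect} puts us in the exceptional sets just described. If they are bounded, some normalized eigenfunction $e$ vanishes on $\gamma$. By uniqueness in the Cauchy problem, $e$ is odd under the reflection. So $|e|$ is invariant under a non-discrete group containing $\Gamma$. The closure of this group contains $G$, since its Lie algebra is invariant under $\Ad\Gamma$. Hence $e=0$, which is absurd.
\end{proof}

To prove Proposition \ref{cover} we need a variant of the Bourgain--Gamburd estimate, in which non-concentration is assumed at a single scale. For $h_1,h_2,h_3\in PSL_2(\C)$ put
\[\cD(h_1,h_2,h_3)=\tr[h_1^{-1}h_2,h_1^{-1}h_3]-2,\]
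where the bracket is the group commutator. This function is unchanged when the three arguments are translated, on either side, or inverted. It vanishes when $h_1^{-1}h_2$ and $h_1^{-1}h_3$ have a common eigenvector. We write $\|\cdot\|$ for $L^2$ norms, allow Hilbert space valued functions, and set
\[\|F\|_*=\|\nabla F\|+\|(\mathcal C+\lambda^2)F\|.\]

\begin{proposition}\label{gap}
Let $K\ge1$. For every sufficiently small $a>0$ there is $\tau>0$ such that the following holds when $\lambda$ is large and $\frac a2\log\lambda\le T\le a\log\lambda$. Let $\nu$ be a probability measure on a ball of radius $e^{-2T}$ in $G$ with
\begin{equation}\label{noncon}
\nu^{\otimes3}\{|\cD|\le e^{-KT}\}\le e^{-T/4}.
\end{equation}
If this ball and $\supp F$ lie in a fixed compact set, then
\[\Big\|\int F(h\,\cdot)\,d\nu(h)\Big\|\le\lambda^{-\tau}\big(\|F\|+\lambda^{-7/4}\|F\|_*\big).\]
\end{proposition}
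\begin{proof}
Let $N(\cdot,\delta)$ be the covering number, and let $\nu_\delta$ be the convolution of $\nu$ with the uniform probability density on the $\delta$-ball about the identity. We use two known results, valid in a fixed neighbourhood of the identity for small $\delta$.

(BSG) If $\nu'$ is a symmetric probability measure and $\|\nu'_\delta*\nu'_\delta\|\ge\delta^\epsilon\|\nu'_\delta\|$, then there is a bounded symmetric set $H$ with these properties: $H^2$ is covered by $\delta^{-C\epsilon}$ left translates of $H$; $N(H,\delta)\le\delta^{-3-C\epsilon}\|\nu'_\delta\|^{-2}$; and the $C\delta$-neighbourhood of some left translate of $H$ has $\nu'$-measure at least $\delta^{C\epsilon}$. This is Tao's Balog--Szemer\'edi--Gowers theorem \cite[Theorem 6.10]{Tao} applied to dyadic level sets, as in the proof of \cite[Lemma 2.5]{BdS}.

(P) For every $\kappa>0$ there is $\epsilon_0>0$ such that $N(S^3,\delta)>\delta^{-\epsilon_0}N(S,\delta)$, provided that $N(S,\delta)\le\delta^{-2.9}$, that $N(S,\rho)\ge\delta^{\epsilon_0}\rho^{-\kappa}$ for all $\rho\ge\delta$, and that $S$ is not within $\delta^{\epsilon_0}$ of a proper closed connected subgroup. This is \cite[Theorem 3.9]{dS}.

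After inverting and translating $\nu$, the operator is $F\mapsto\nu*F$, and $\nu$ is supported within $O(e^{-2T})$ of the identity. Normalize $\|F\|+\lambda^{-7/4}\|F\|_*=1$ and suppose that $\|\nu*F\|>\lambda^{-\tau}$. Put $\delta=\lambda^{-2}$.

For $f$ supported in the unit ball and $t\ge1$, the principal series satisfies $\|\pi_t(f)\|\le Ct^{-1/2}\|f\|$. Indeed, in the compact picture $t\mapsto\pi_t(f)$ is the Fourier transform of a Hilbert--Schmidt valued function with support in a fixed interval and $L^2$ norm $O(\|f\|)$. So it equals its convolution with a fixed Schwartz function, and the claim follows because the Plancherel density is comparable to $t$. The spectral part of $F$ outside the principal series with $t\ge\lambda/2$ has norm $O(\lambda^{-1/4})$, and smoothing at scale $\delta$ changes $F$ by $O(\lambda^{-1/4})$. Hence, for every probability measure $\nu'$ near the identity,
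\[\|\nu'*F\|\le C\lambda^{-1/4}+C\lambda^{-1/2}\|\nu'_\delta\|.\]

Let $\nu^{(i)}=(\check\nu*\nu)^{*2^i}$, where $\check\nu$ is the image of $\nu$ under inversion. The spectral theorem gives $\|\nu^{(i)}*F\|\ge\lambda^{-2^{i+1}\tau}$. So for any $\epsilon>0$, if $\tau$ is small enough, then $\lambda^{1/4}\le\|\nu^{(i)}_\delta\|\le C\delta^{-3/2}$ for all $i\le5/\epsilon$. Since $\|\nu^{(i+1)}_\delta\|\le C\|\nu^{(i)}_\delta*\nu^{(i)}_\delta\|$, one of these measures satisfies the hypothesis of (BSG). It is an average of left translates of $\nu$. Thus a set $\Sigma\subset\supp\nu$ with $\nu(\Sigma)\ge\delta^{C\epsilon}$ lies within $C\delta$ of a left translate of $H$. For $S=\Sigma^{-1}\Sigma$ and each fixed $k$ we get
\begin{equation}\label{small}
N(S^k,\delta)\le\delta^{-11/4-Ck\epsilon}.
\end{equation}

We take $\epsilon$ so small that $\nu(\Sigma)\ge e^{-T/100}$. By \eqref{noncon}, a ball of radius $e^{-KT}$ has $\nu$-measure at most $e^{-T/12}$. So $S$ contains an $e^{-KT}$-separated set $S_0$ with $|S_0|\ge e^{T/20}$. It also contains $h_1,h_2$ with $|\cD(1,h_1,h_2)|>e^{-KT}$. Every proper closed connected subgroup of $G$ has a common complex eigenvector, so $S$ is not within $ce^{-KT}$ of such a subgroup. Also, if $\Ad h_1$ and $\Ad h_2$ preserve a line in $\fg$, then $\cD(1,h_1,h_2)=0$. Therefore \L ojasiewicz's inequality gives
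\begin{equation}\label{loj}
\max_{i=1,2}|\Ad(h_i)Y\wedge Y|\ge e^{-CKT}|Y|^2,\qquad Y\in\fg.
\end{equation}

We now transport $S_0$ to all smaller scales. Write $|v|=|\log v|$ for $v$ near the identity. By \eqref{loj}, one of the commutators $[h_i,v]$ has size between $e^{-CKT}|v|$ and $e^{-T}|v|$. Start from $h_1$ and iterate. For each $\rho\in[\delta,e^{-T}]$ we obtain $v\in S^{k_0}$ with $e^{-CKT}\rho\le|v|\le\rho$, where $k_0$ depends only on $a$. By \eqref{loj} again, for some $v'=h_ivh_i^{-1}$ the lines through $\log v$ and $\log v'$ make an angle at least $e^{-CKT}$. In $\fg$ we have $|[Y,Y']|\asymp|Y\wedge Y'|$. So the pairs $(hvh^{-1},hv'h^{-1})$, $h\in S_0$, are $e^{-C'KT}\rho$-separated. One of the two coordinates then yields $e^{T/50}$ points of size $O(\rho)$ which are $\frac13e^{-C'KT}\rho$-separated.

Do this for $\rho=e^{-2iC'KT}$, $i=1,2,\dots$, and multiply the resulting sets. For some $k_1$ depending only on $a$ and $K$, we obtain
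\[N(S^{k_1},\rho)\ge e^{-T}\rho^{-\kappa}\quad(\rho\ge\delta),\qquad\kappa=\frac1{100C'K}.\]
The exponent $\kappa$ does not depend on $a$. So we can take $a$ small enough that $ce^{-KT}\ge\delta^{\epsilon_0}$, and then $\epsilon$ small in terms of $k_1$ and $\epsilon_0$. By \eqref{small}, (P) applies to $S^{3^ik_1}$ for every $i\le3/\epsilon_0$. The resulting growth contradicts \eqref{small}.
\end{proof}

We turn to the proof of Proposition \ref{cover}. Fix
\[B=\lceil80/\eta\rceil,\qquad m=\lceil512B/\eta\rceil,\qquad J=15m,\]
and a relatively compact open fundamental domain for $\Gamma_{p_*}$ in $G$, with null boundary. Then fix a large integer $L$, as required in Lemma \ref{jets} below.

\subsection*{The random process}
Let $\mathcal Y$ be the set of points in the unit ball of $\fg\otimes\fm$ whose coordinates lie in $e^{-L}\mathbb Z$. Let $V$ be given by Lemma \ref{dense} at $p_*$. Its translates by $\Gamma_{p_*}$ cover almost all of $\cG$, and the conclusion about the normal subgroup $G_A^1$ holds for each of them. Choose finitely many smooth functions $0\le\varphi_i\le1$ with disjoint compact supports in the fundamental domain, each support lying over one translate. We do this so that some smooth $0\le\chi\le1$ with $\int\chi\,dg\ge3/4$ is supported in the interior of $\{\sum\varphi_i=1\}$.

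For each $i$ and $Y\in\mathcal Y$ choose $h=h(i,Y)\in\Lambda^+$, admissible near $\supp\varphi_i$, whose jet is within $\epsilon_*$ of $\exp Y$. We arrange that $h(i,0)=1$ and $h(i,-Y)=h(i,Y)^{-1}$. Here $\epsilon_*$ is sufficiently small in terms of all earlier choices. In particular $h_{p_*}$ is very close to the identity.

Choose $\cU$ so small that these properties persist for $p\in\cU$. Shrinking it further, we fix a slight open enlargement $\cF$ of the fundamental domain and a compact set $\cF_0\subset\cF$ which maps onto $X_p$ for all $p\in\cU$. We can assume that the points of $X_p$ near the supports of the $\varphi_i$ have only one lift in $\cF$. On $L^2(X_p)$ define
\[\cK F(g)=F(g)+\frac1{|\mathcal Y|}\sum_{i,Y}\varphi_i(g)\varphi_i(h_pg)\big(F(h_pg)-F(g)\big),\qquad g\in\cF,\]
where $h=h(i,Y)$. This is a self-adjoint Markov operator. Put $\cK_z=1-z+z\cK$ and $UF(g)=F(ga_L)$. Note that $\|\cK_z\|\le1$ when $|z-\frac12|\le\frac12$.

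For real $z\in[1-e^{-mL},1]$, the operator $U\cK_z$ defines a Markov chain $\mathbf x_0,\mathbf x_1,\dots$ preserving $dg$. Each step consists of flowing for time $L$ and then jumping according to $\cK_z$. We \emph{mark} the step with probability equal to the value of $\chi$ just before the jump.

For $2^l\le\lambda<2^{l+1}$ put
\[n=\lfloor al\log2/L\rfloor,\qquad T=nL,\qquad\theta=e^{-2BT}.\]
The constant $K$ will be chosen large in terms of $s$, and then $a$ small. From now on, constants $C$ may depend on the process, but not on $K$, $a$ or $l$.

A \emph{block} consists of $n$ consecutive steps. For $\mathbf n=(n_1,\dots,n_b)$ put
\[\cM_{\mathbf n}F(\mathbf x_0)=\mathbb E\big[F(\mathbf x_{bn}a_{-bT});\ \text{the $i$-th block has $n_i$ marks for each }i\big].\]
This is a contraction on $L^2(X_p)$. Call $\mathbf n$ \emph{good} if $10\le b\le B$ and $n_1,n_b\ge\eta n/8$.

\subsection*{A lower bound}
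Consider a sequence as in Proposition \ref{cover}, and fix $\beta>0$. We claim that for large $j$, with $p=p_j$ and $\lambda=\lambda_j$, there are $z\in[1-e^{-mL},1]$, a good $\mathbf n$, and a function $F$ such that
\begin{equation}\label{lowerM}
\|F\|\le1,\qquad\|F\|_*\le\lambda^{3/2},\qquad\|\cM_{\mathbf n}F\|\ge e^{-2\beta Bn}.
\end{equation}

Let $\Psi$ be $\Psi e_j$ divided by its $L^2(X_p)$ norm, which tends to one. Apply \eqref{egorov} to $e_j$ and to the functions $e_j\circ h_{p_j}-e_j$, and use \eqref{sym}. Uniformly for $0\le i\le Bn$ we get
\begin{equation}\label{means}
\langle\chi U^{-i}\Psi,U^{-i}\Psi\rangle\ge\tfrac34\eta-o(1),\qquad\|(\cK-1)U^{-i}\Psi\|=o(1).
\end{equation}
Let $z(\zeta)$ map the strip $0<{\rm Re}\,\zeta<1$ conformally onto the disc $|z-\frac12|<\frac12$ slit along $[1-e^{-mL},1]$. We take the left edge to the circle, the right edge to the slit, and $0$ to $0$. Consider
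\[\Phi(\zeta)=\Big\langle\Big(U\big(1-\chi+e^{\beta\zeta}\chi\big)\cK_{z(\zeta)}\Big)^{Bn}U^{-Bn}\Psi,\Psi\Big\rangle.\]
This function is bounded and holomorphic in the strip, and extends holomorphically near $0$. We have $\Phi(0)=1$ and $|\Phi|\le1$ on the left edge. By \eqref{means}, ${\rm Re}\,\Phi'(0)\ge\beta\eta Bn/2$ for large $j$. The three lines theorem therefore gives
\[\sup_{{\rm Re}\,\zeta=1}|\Phi(\zeta)|\ge e^{\beta\eta Bn/2}.\]

On the right edge $z$ is real, and $\Phi=\sum_{\mathbf n}e^{\beta\zeta\sum n_i}\langle\cM_{\mathbf n}\Psi,\Psi\rangle$. The sum has $(n+1)^B$ terms. Those with $\sum n_i<\eta Bn/4$ contribute at most $(n+1)^Be^{\beta\eta Bn/4}$. Hence $\|\cM_{\mathbf n}\Psi\|\ge e^{-2\beta Bn}$ for some $z$ and some $\mathbf n$ with $\sum n_i\ge\eta Bn/4$. At least $\eta B/8\ge10$ of these $n_i$ are at least $\eta n/8$. Keep the blocks from the first such index to the last. The earlier blocks act by contractions and can be dropped. Let $F$ be obtained from $\Psi$ by applying the later blocks and the appropriate power of $U$. Each of $U^{\pm1}$, $\chi$ and $\cK_z$ is bounded for the norm $\|\cdot\|+\|\cdot\|_*$, uniformly in $\lambda$. So $\|F\|_*\le e^{CT}\lambda^{5/4}\le\lambda^{3/2}$ for small $a$. This proves \eqref{lowerM}.

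\subsection*{An upper bound}
We approximate $\cM_{\mathbf n}$ by a matrix of convolution operators. Cover the range of $(p,z)$ by $O(r^{-d-1})$ boxes of side $r=e^{-C_1T}$, with $C_1$ large. Fix a box, a point $(p_0,z_0)$ in it, and a good $\mathbf n$. Cover $\cF_0$ by disjoint cells $Q\subset\cF$ of diameter $O(\theta)$ and volume comparable to $\theta^3$, and choose $g_Q\in Q$.

Lift the chain to $G$. Each jump is then left multiplication by the image of $1$ or of a $\pi$-conjugate of some $h(i,Y)$. A \emph{history} is the sequence of these elements of $\Lambda^+$ and of the marks. If $v$ is the product of the jumps, the chain started at $g$ ends at $v_pga_{bT}$. The \emph{weight} of a history for $Q$ is the infimum of its probability over $g\in Q$ and $(p,z)$ in the box.

Fix an initial part of a history and reduce the position to $\cF$ by an element of $\pi$. The resulting word has length $O(T)$. So, as $g$ and $p$ vary, the reduced position varies by $O(\theta e^{BT}+re^{CT})=O(e^{-T})$. The one-step probabilities are Lipschitz and have boundedly many outcomes. Hence the weights of all histories add up to at least $(1-Ce^{-T})^{Bn}\ge1-e^{-T/2}$.

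For each history of positive weight with the marks prescribed by $\mathbf n$, choose $w\in\pi v$ such that $w_{p_0}g_Q$ lies in a cell $Q'$. Let $\kappa_{QQ'}$ be the total weight assigned to $Q'$, and let $\nu_{QQ'}$ be the corresponding probability distribution of $w$. These words have length $O(T)$. So $w_pQ$ lies within $O(\theta)$ of $Q'$ throughout the box, if $C_1$ is large. Since the chain preserves $dg$,
\begin{equation}\label{schur}
\sum_{Q'}\kappa_{QQ'}\le1,\qquad\sum_Q\kappa_{QQ'}\le C.
\end{equation}
Call $(Q,Q')$ \emph{heavy} if $\kappa_{QQ'}\ge\theta^4$. For each $Q$ the other pairs have total weight $O(\theta)$. Therefore the Cauchy--Schwarz inequality gives
\begin{equation}\label{freeze}
\cM_{\mathbf n}F(g)=\sum_{Q':\,(Q,Q')\text{ heavy}}\kappa_{QQ'}\int F(w_pg)\,d\nu_{QQ'}(w)+\mathcal R(g),\qquad g\in Q,
\end{equation}
where the $L^2$ norm of $\mathcal R$ on the union of the cells is at most $Ce^{-T/4}\|F\|$.

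\begin{lemma}\label{param}
Let $(Q,Q')$ be heavy. The parameters $p$ in the box for which the image of $\nu_{QQ'}$ under $w\mapsto w_p$ violates \eqref{noncon} can be covered by $e^{CT}$ balls of radius $e^{CT-KT/C}$.
\end{lemma}

We postpone the proof and finish proving Proposition \ref{cover}. Let $E_l$ be the union of these balls over all boxes, all good $\mathbf n$ and all heavy pairs. The number of balls is still at most $e^{CT}$. Since $T$ is comparable to $l$, we have $\sum N_lr_l^s<\infty$ once $K$ is large in terms of $s$. Now fix $a$ small enough for Proposition \ref{gap} and the preceding estimates.

Let $p\in\cU\setminus E_l$, $\|F\|\le1$ and $\|F\|_*\le\lambda^{3/2}$. In \eqref{freeze} we may replace $F$ by $\psi_{Q'}F$, where $\psi_{Q'}$ is a cutoff at scale $\theta$ near $Q'$. These cutoffs have bounded overlap, so
\[\sum_{Q'}\big(\|\psi_{Q'}F\|+\lambda^{-7/4}\|\psi_{Q'}F\|_*\big)^2\le C+C\theta^{-4}\lambda^{-1/2}\le C.\]
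Proposition \ref{gap} and Schur's test with \eqref{schur} now give
\[\|\cM_{\mathbf n}F\|\le C\lambda^{-\tau}+Ce^{-T/4}.\]
Since $\beta$ can be chosen after $\tau$, this contradicts \eqref{lowerM}. Hence $p_j\in E_l$ for large $j$, and Proposition \ref{cover} is proved.

\section{Proof of the Lemmas}
\begin{proof}[Proof of Lemma \ref{dense}]
We write $\Gamma=\Gamma_p$, and let $\Lambda$ act on $\HH$ and $\partial\HH$ through $p$. Since $p$ is not rigid, there is a nearby $p'\ne p$ with $\ker p'\supset\ker p$. Let $\xi$ be the homeomorphism of $\partial\HH$ with $\xi\alpha_p=\alpha_{p'}\xi$ for $\alpha\in\pi$, and put $\sigma'=\xi^{-1}\sigma_{p'}\xi$. Every relation between $\Gamma$ and $\sigma$ then remains true when $\sigma$ is replaced by $\sigma'$.

\smallskip
\noindent\textbf{Step 1: $\sigma$ and $\sigma'$ do not agree on any interval.}
Suppose that they agree on an open interval $I$. Let $\Gamma'$ be the closed group of isometries $h$ for which $\xi h\xi^{-1}$ is a M\"obius map. It contains $\Gamma$. If it is not discrete then it contains $G$, so $\xi$ is M\"obius. Then $p$ and $p'$ have the same surface, $\xi$ is the identity, and $\sigma_p=\sigma_{p'}$. This contradicts $p'\ne p$. So $\Gamma'$ is discrete.

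Let $ga_t$ tend to $x\in I$. Choose $\alpha_t,\alpha'_t\in\Gamma$ such that $\alpha_tga_t$ and $\alpha'_t\sigma ga_t$ stay bounded. The isometries $h_t=\alpha'_t\sigma\alpha_t^{-1}$ are bounded, and $\xi h_t\xi^{-1}$ is M\"obius on $\xi(\alpha_tI)$. The complement of $\alpha_tI$ has diameter tending to zero. So every limit point of $h_t$ lies in $\Gamma'$. This means that $\sigma ga_t$ approaches the orbit $\Gamma'ga_t$. By discreteness it is asymptotic to $hga_t$ for a single $h\in\Gamma'$, and thus $\sigma x=hx$. Since $I$ is uncountable, one $h$ serves for three points $x$. Hence $\sigma\in\Gamma'$, and the geodesic is a mirror. This is a contradiction.

\smallskip
\noindent\textbf{Step 2: a set of words without relations.}
By Step 1 and Baire's theorem we can choose $\ell\in\Omega$ with two properties. First, the set $E$ of endpoints of $\ell$ and $\sigma\ell$ is disjoint from $\sigma'E$. Second, no nontrivial element of $\Gamma$ takes one of $\ell,\sigma\ell$ to one of $\ell,\sigma\ell$. Let $I$ be a neighbourhood of $E$ such that $I$ and $\sigma'I$ are disjoint and do not cover the circle.

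For a sufficiently small $\sigma$-invariant neighbourhood $O\Subset\Omega\cup\sigma\Omega$ of $\{\ell,\sigma\ell\}$ we have
\begin{equation}\label{pingpong}
\alpha\in\Gamma\setminus\{1\},\quad\alpha O\cap O\ne\emptyset\quad\Longrightarrow\quad\alpha(\partial\HH\setminus I)\subset I.
\end{equation}
Indeed, as $O$ shrinks such elements tend to infinity. Along a subsequence they converge to a constant $x_+$, locally uniformly off a point $x_-$. They carry a geodesic near $\{\ell,\sigma\ell\}$ to another one, which forces $x_\pm\in E$.

Let $w=\sigma\alpha_{k-1}\sigma\cdots\alpha_1\sigma$ be a reduced word, $k\ge1$. Suppose that on some geodesic every letter $\sigma$ of $w$ is applied inside $O$. We claim that
\begin{equation}\label{free}
w_p\notin\Gamma.
\end{equation}
Otherwise $\alpha w_p=1$ for some $\alpha\in\Gamma$ with $\alpha O\cap O\ne\emptyset$, and $k\ge2$ by orientation. Replace $\sigma$ by $\sigma'$ in this relation, and apply it to a point outside $I\cup\sigma'I$. By \eqref{pingpong}, the image lies in $I$ if $\alpha\ne1$ and in $\sigma'I$ if $\alpha=1$. This contradiction proves \eqref{free}.

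\smallskip
\noindent\textbf{Step 3: small elements.}
Fix a point $o\in\HH$ with $\sigma o=o$. Let $O_t\subset G$ consist of the vectors over $O$ based within distance $t$ of $o$. For large $t$, this $\sigma$-invariant set has volume at least $ct$ and meets each $\Gamma$-orbit in at most $Ct$ points. The operator
\[\mathcal AF(\Gamma g)=\sum_{\alpha\in\Gamma:\ \alpha g\in O_t}F(\Gamma\sigma\alpha g)\]
is self-adjoint, so $\langle\mathcal A^{2k}1,1\rangle\ge\langle\mathcal A1,1\rangle^{2k}\ge(ct)^{2k}$. Hence some $g$ in a fixed compact set is the origin of at least $(ct)^{2k}$ walks $w=\sigma\alpha_{2k}\cdots\sigma\alpha_1$ in which each $\sigma$ is applied inside $O_t$.

These are walks in a subtree of degree at most $Ct$ of the tree with vertex set $\pi\backslash\Lambda$. The adjacency operator of such a subtree has norm at most $2\sqrt{Ct}$. So, for a fixed large $t$, the walks have at least $2^k$ distinct endpoints. Choose one word for each endpoint. By \eqref{free}, their images $w_p$ are distinct.

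The letters of these words lie in a fixed finite set, and their partial products are bounded. Therefore they are all admissible on a ball of fixed radius about the geodesic of $g$, and their jets have size $O(k^J)$. By the pigeonhole principle, two of the jets are exponentially close. Take quotients and pass to a subsequence. We obtain $h_k\in\Lambda^+$, all admissible on one nonempty open set $V_0$, with
\begin{equation}\label{smallelements}
\jet_ph_k\to1,\qquad(h_k)_p\ne1.
\end{equation}
Conjugating by an element of $\pi$ and shrinking $V_0$, we may assume that $V_0\subset\Omega$.

\smallskip
\noindent\textbf{Step 4: the local Lie algebra.}
Let $\mathcal H(V)$ be the closure in the statement of the lemma. For $\ell\in\cG$, let $\fh_\ell$ be the set of $Y\in\fg\otimes A$ such that, for some neighbourhood $V$ of $\ell$, we have $\exp(tY)\in\mathcal H(V)$ for all small $|t|$. Inverses and products of small elements of $\mathcal H(V)$ lie in $\mathcal H(V')$, for $V'\Subset V$, as long as all partial products keep $\overline{V'}$ inside $V$. As in the proof of Cartan's closed subgroup theorem, this gives:

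\smallskip
$(*)$ If $Y_k\to0$, $\exp Y_k\in\mathcal H(V)$ and $Y_k/|Y_k|\to Y$, then $Y\in\fh_\ell$ for all $\ell\in V$.
\smallskip

\noindent Applying $(*)$ to $\exp(Y/k)\exp(Y'/k)$ shows that $\fh_\ell$ is a real vector space. Clearly $\fh_{\ell'}\supset\fh_\ell$ for $\ell'$ near $\ell$. Near a point of $V_0$ where the dimension is maximal, $\fh_\ell$ is therefore equal to a fixed space $\fh$. Let $V\subset V_0$ be such a neighbourhood.

If $w\in\Lambda^+$ is admissible at $\ell$, then $\Ad(\jet_pw)\fh_\ell=\fh_{w\ell}$. So $\fh$ is preserved by the elements of $\pi$ and of $\sigma\pi\sigma$ whose oriented axes lie in $V$. These elements generate both groups. Indeed, axes are dense in $\cG$, and if $\alpha$ has its axis in $V$, then so does $\alpha^k\alpha'\alpha^k$ for any $\alpha'$ in the same group and large $k$. Thus $\fh$ is invariant under the real algebra $\mathcal S\subset M_3(A)$ spanned by $\Ad(\jet_p\Lambda^+)$.

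We claim that $\mathcal S=M_3(A)$. By Burnside's theorem, $\mathcal S$ maps onto $M_3(\R)$, and the kernel is nilpotent. Lifting matrix units shows that $\mathcal S$ is conjugate to $M_3(A')$ for a subalgebra $A'\subset A$. If $A'\ne A$, some nonzero tangent vector at $p$ annihilates $A'$. Along this vector the adjoint representation of $\Lambda^+$ changes, to first order, by a conjugation. We may take the conjugation in $G$, because ${\rm ad}\,\fg$ has an invariant complement in ${\rm End}\,\fg$. Restricting to $\pi$ shows that the $\mathcal T$-component of the vector vanishes, and then so does the infinitesimal conjugation. Restricting to $\sigma\pi\sigma$ now shows that the $\cG$-component vanishes. This contradiction proves the claim.

It follows that $\fh=\fg\otimes\mathfrak i$ for an ideal $\mathfrak i$ of $A$. Let $Y_1,\dots,Y_N$ be a basis of $\fh$. Using \eqref{smallelements}, write
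\[\jet_ph_k=\exp(Z_k)\exp(t_{k1}Y_1)\cdots\exp(t_{kN}Y_N),\]
where $t_{ki}\to0$ and $Z_k\to0$ in a fixed complement of $\fh$. Then $\exp Z_k\in\mathcal H(V')$ for a fixed small $V'\subset V$. If $\mathfrak i\subset\fm$, then $Z_k\ne0$, since $(h_k)_p\ne1$. But then $(*)$ produces a unit vector of $\fh$ in its complement. So $\mathfrak i=A$, and $\mathcal H(V')$ contains a neighbourhood of the identity. Finally, $G_A^1$ acts trivially on $\cG$, and each of its elements is a power of a small one. So $G_A^1\subset\mathcal H(V'')$ for any $V''\Subset V'$.
\end{proof}

The proof of Lemma \ref{param} needs two more lemmas. Consider a path of $k=bn$ steps of the chain with parameters $(p_0,z_0)$, where $10\le b\le B$. Choose lifts $g_0,g_k\in\cF$ of its endpoints. Together with the history they determine $W\in\Lambda^+$ with $g_k=W_{p_0}g_0a_{bT}$. For complex $q$ near $p_0$, write
\begin{equation}\label{bruhat}
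g_k^{-1}W_qg_0=u\begin{pmatrix}u^{-2}-xy&y\\-x&1\end{pmatrix}.
\end{equation}
This is the M\"obius map $v\mapsto y+u^{-2}v/(1-xv)$. At $q=p_0$ it equals $a_{-bT}$. From now on all jets are taken at $p_0$.

\begin{lemma}\label{jets}
The functions $x,y,u^2$ are holomorphic on a fixed complex ball about $p_0$, where
\begin{equation}\label{hyp}
|x|,|y|\le\tfrac12,\qquad e^{9T}\le|u|^2\le e^{CT}.
\end{equation}
Let $Z\subset A$ be an affine subspace of codimension $m$. For the stationary chain conditioned on $\mathbf x_k$, and any given lift $g_k$,
\[\mathbb P\big(\text{the last block has at least $\eta n/8$ marks and }\dist(\jet y,Z)\le e^{-1.2T}\big)\le\theta^8.\]
Here $g_0$ may be any lift. The same holds for $x$ and the first block, given $g_0$.
\end{lemma}
\begin{proof}
A product of $t$ matrices in $SL_2(\C)$, each sufficiently close to $a_{-1}$, satisfies
\begin{equation}\label{cone}
|x|,|y|\le\tfrac12,\qquad e^{0.9t}\le|u|^2\le e^{1.1t}.
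\end{equation}
This is because each factor, and its transpose, maps the disc $|v|\le\frac12$ into itself with derivative close to $e^{-1}$.

Lift the intermediate points to $\cF$, so that $g_i'=(\alpha_i)_{p_0}g_{i-1}a_L$ and $g_i=(h_i)_{p_0}g'_i$. Here $\alpha_i\in\pi$, and $h_i$ is the jump. The matrix \eqref{bruhat} is $R_kP_k\cdots R_1P_1$, where
\[P_i=(g'_i)^{-1}(\alpha_i)_qg_{i-1},\qquad R_i=g_i^{-1}(h_i)_qg'_i.\]
Reducing to $\cF$ at integer times splits $P_i$ into $L$ factors from a fixed compact family, each equal to $a_{-1}$ at $p_0$. So \eqref{cone} applies to $P_i$ on a complex ball independent of $L$. Since $R_i(p_0)=1$, it applies on a smaller fixed ball to all partial products. This gives \eqref{hyp}.

In this paragraph and the next two, constants are independent of $L$ unless indicated. Let the matrices act on $\fm$ through their jets. By Cauchy's estimates, $|P_i(0)|\le C$. Also, for $v$ in any fixed bounded subset of $\fm$ and $L$ large,
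\begin{equation}\label{contract}
|P_i(v)-P_i(0)|\le e^{-L/2}.
\end{equation}
The jets of the $R_i$ lie in a fixed compact subset of $G_A^1$. By induction, the jets of the $y$-coordinates of all partial products are bounded by a constant. Transposition reverses the order of the factors and interchanges $y$ with $-x$. So the same is true of the $x$-coordinates.

Now run the chain backwards from $g_k$. Since $\cK$ is self-adjoint, the reversed jumps have the same law as the forward ones. Call a partial backward path \emph{viable} if it has a continuation with $\dist(\jet y,Z)\le e^{-1.2T}$. Suppose that we have reached $g_i$, with $i>k-n$. Suppose also that $g_i$ is so close to $\supp\chi$ that $\cK$ gives the same probability to all $Y\in\mathcal Y$. This is the case whenever step $i$ is marked. The product $R_kP_k\cdots R_{i+1}P_{i+1}$ is already determined. Denote the jets of its coordinates by $\bar x,\bar y,\bar u^2$. Then
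\[\jet y=\bar y+\bar u^{-2}\frac{R_i(v)}{1-\bar xR_i(v)},\qquad v=P_iR_{i-1}\cdots P_1(0).\]
By \eqref{cone} and Cauchy's estimates, $|\bar u^2|\le C_Le^{1.1T}$. So, for large $T$, viability requires
\begin{equation}\label{slab}
\dist\Big(\frac{R_i(v)}{1-\bar xR_i(v)},Z'\Big)\le e^{-L},\qquad Z'=\bar u^2(Z-\bar y).
\end{equation}
The affine subspace $Z'$ has codimension $m$ and is already determined.

The jump moves $g_i$ by only $O(\epsilon_*)$, so there are $O(1)$ possibilities for $\alpha_i$. By \eqref{contract}, $v$ lies within $2e^{-L/2}$ of one of $O(1)$ points determined by $g_i$, whatever the jump and the continuation are. With probability $z_0\ge1-e^{-mL}$, the jet of $R_i$ is within $O(\epsilon_*)$ of $g_i^{-1}\exp(Y)g_i$, with $Y$ uniform in $\mathcal Y$. The group $G_A^1$ acts transitively on $\fm$. So for fixed $v$ the map
\[Y\mapsto\frac{R(v)}{1-\bar xR(v)},\qquad R=g_i^{-1}\exp(Y)g_i,\]
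is a submersion onto $\fm$. By compactness it sends Lebesgue measure on a fixed ball to a measure with uniformly bounded density and support. Since $\fm$ is a hyperplane in $A$, the conditional probability of remaining viable is at most
\[e^{-mL}+Ce^{-(m-1)L/2}\le e^{-mL/4},\]
provided $L$ is large.

It follows that the probability of remaining viable through $\eta n/8$ such steps is at most $e^{-m\eta T/32}\le\theta^8$. For $x$, transpose the product and run the chain forwards.
\end{proof}

\begin{lemma}\label{zeros}
Let $f=(f_1,\dots,f_k)$ be holomorphic on a fixed ball about $0$ in $\C^d$, with $|f|\le e^{C_0T}$. Suppose that $|f|\ge\frac12$ on a sphere $|q|=\rho$, where $\rho\le e^{-T/C_0}$ and $T$ is large. Then $\{|q|\le\rho:\ |f(q)|\le\delta\}$ is covered by $C$ balls of radius $e^{CT}\delta^{1/C}$, where $C$ does not depend on $f$, $T$ or $\delta$.
\end{lemma}
\begin{proof}
Let $F$ be $f$ multiplied by a random $d\times k$ matrix with independent entries, uniform in the unit disc. At each point of the sphere, $\mathbb P(|F|\le2t)\le Ct^{2d}$. A net of $e^{CT}t^{-(2d-1)}$ points controls $F$ on the sphere to within $t$. So for a suitable $t=e^{-CT}$, some choice of the matrix gives $|F|\ge t$ on the whole sphere.

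Thus $F$ maps $\{|q|<\rho,\ |F|<t\}$ properly to the ball of radius $t$. If this set is nonempty, the map is a finite branched covering of some degree $N\ge1$. A Taylor polynomial of bounded degree approximates $F$ to within $t/2$ on $|q|\le\rho$. The theorems of Rouch\'e and B\'ezout therefore give $N\le C$. For each coordinate $q_i$, consider
\[P(\zeta,v)=\prod_{F(q)=v}(\zeta-q_i),\]
with multiplicities. It is holomorphic in $v$, and bounded for $|\zeta|\le1$, $|v|<t$. Since $P(q_i,F(q))=0$, Schwarz's lemma gives $|P(q_i,0)|\le C|F(q)|/t$. So $q_i$ is within $(C|F(q)|/t)^{1/N}$ of one of $N$ fixed numbers. This proves the lemma when $C\delta<t$, and otherwise it is trivial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{param}]
Write $\nu=\nu_{QQ'}$. Choose $\alpha\in\pi$ with $\bar g=\alpha_{p_0}g_{Q'}a_{bT}\in\cF_0$. Let $x_w,y_w,u_w$ be the coordinates of $\bar g^{-1}(\alpha w)_qg_Q$, as in \eqref{bruhat}.

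Take a path which starts at $g_0\in Q$ and has a history belonging to $w$. Its endpoint has the lift $g_k=(\alpha w)_{p_0}g_0a_{bT}$, which is within $O(\theta e^{BT})=O(e^{-9T})$ of $\bar g$. So the functions $x,y$ of this path differ from $x_w,y_w$ by $O(e^{-9T})$ on the complex ball, and \eqref{hyp} holds for $w$ up to constant factors. The weights are lower bounds for the true probabilities at every $g_0\in Q$. Lemma \ref{jets} therefore gives, for every affine subspace $Z$ of codimension $m$,
\begin{equation}\label{spread}
\nu\{w:\ \dist(\jet y_w,Z)\le e^{-1.3T}\}\le\frac{C\theta^8}{\theta^3\kappa_{QQ'}}\le e^{-T}.
\end{equation}
The same holds for $x_w$.

For a triple $\mathbf w=(w_1,w_2,w_3)$ put $f_{\mathbf w}(q)=\cD((w_1)_q,(w_2)_q,(w_3)_q)$. By translation invariance we may compute it from the matrices $W_i$ with coordinates $x_i=x_{w_i}$, $y_i=y_{w_i}$, $u_i=u_{w_i}$. Up to errors $O(e^{-9T})$, the matrices $u_i^{-1}W_i$ and $u_i^{-1}W_i^{-1}$ are the rank one matrices $(y_i,1)^t(-x_i,1)$ and $(1,x_i)^t(1,-y_i)$. Hence
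\begin{align*}
f_{\mathbf w}+2&=\tr(W_2W_1^{-1}W_3W_2^{-1}W_1W_3^{-1})\\
&=(u_1u_2u_3)^2\Big(\pm\prod_{i<j}(x_i-x_j)(y_i-y_j)+O(e^{-9T})\Big).
\end{align*}
So $|f_{\mathbf w}|\le e^{CT}$ on the complex ball. Moreover, wherever $|f_{\mathbf w}|\le1$, one of the six differences is $O(e^{-1.5T})$.

Let $\varrho=e^{-T/(10m)}$, and fix complex points $q_1,\dots,q_{6m}$ with $|q_i-p_0|=i\varrho$. We claim that
\begin{equation}\label{manypoints}
\nu^{\otimes3}\{\mathbf w:\ |f_{\mathbf w}(q_i)|\le1\text{ for all }i\}\le Ce^{-T}.
\end{equation}
For such a triple, one difference is $O(e^{-1.5T})$ at $m$ of the points. Since $J=15m$, so is its jet. The points are $\varrho$-separated. By Lagrange interpolation, this jet is within $C\varrho^{-m}e^{-1.5T}=Ce^{-1.4T}$ of the space of complex polynomials vanishing at these $m$ points. That space has codimension $m$ in $A\otimes\C$. The real part of a Hermitian projection of rank $m$ has at least $m$ eigenvalues $\ge\frac12$. So our real jet is within $Ce^{-1.4T}$ of a real subspace of codimension $m$ which depends only on the points. Conditioning on one of the two words in the difference and using \eqref{spread}, we obtain \eqref{manypoints}.

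Now take $k$ independent random triples, and let $f=(f_{\mathbf w_1},\dots,f_{\mathbf w_k})$. Call $f$ \emph{degenerate} if each of the $6m$ spheres $|q-p_0|=i\varrho$ contains a point where $|f|<\frac12$. In that case $|f|\le1$ at $6m$ points taken from fixed nets of mesh $e^{-CT}$ on these spheres. There are at most $e^{C'T}$ choices of such points, where we can take $C'$ independent of $k$ for large $T$. By \eqref{manypoints}, $f$ is degenerate with probability at most $e^{C'T}(Ce^{-T})^k$. We fix $k$ so large that this is at most $e^{-kT/2}$.

If $f$ is not degenerate, Lemma \ref{zeros} applies on one of the spheres, all of which enclose the box. So the points of the box where every $|f_{\mathbf w_i}|$ is at most $e^{-KT}$ lie in $C$ balls of radius $\rho_K=e^{CT-KT/C}$. On the other hand, let $p$ violate \eqref{noncon}. Then with probability at least $e^{-kT/4}-e^{-kT/2}$, the map $f$ is not degenerate and $p$ is such a point. Taking expectations, we see that a $3\rho_K$-separated set of parameters violating \eqref{noncon} has at most $Ce^{kT/4}$ elements. This proves the lemma.
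\end{proof}

\begin{thebibliography}{99}
\bibitem{BdS} Y. Benoist and N. de Saxc\'e, A spectral gap theorem in simple Lie groups, Invent. Math. 205 (2016).
\bibitem{Bl} M. D. Blair, On logarithmic improvements of critical geodesic restriction bounds in the presence of nonpositive curvature, Israel J. Math. 224 (2018).
\bibitem{BS} M. D. Blair and C. D. Sogge, Concerning Toponogov's theorem and logarithmic improvement of estimates of eigenfunctions, J. Differential Geom. 109 (2018).
\bibitem{BG} J. Bourgain and A. Gamburd, On the spectral gap for finitely-generated subgroups of $SU(2)$, Invent. Math. 171 (2008).
\bibitem{BR} J. Bourgain and Z. Rudnick, Restriction of toral eigenfunctions to hypersurfaces and nodal sets, Geom. Funct. Anal. 22 (2012).
\bibitem{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, Local spectral gap in simple Lie groups and applications, Invent. Math. 208 (2017).
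\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds, Duke Math. J. 138 (2007).
\bibitem{CS} X. Chen and C. D. Sogge, A few endpoint geodesic restriction estimates for eigenfunctions, Comm. Math. Phys. 329 (2014).
\bibitem{DJ} S. Dyatlov and L. Jin, Semiclassical measures on hyperbolic surfaces have full support, Acta Math. 220 (2018).
\bibitem{DZ} S. Dyatlov and M. Zworski, Quantum ergodicity for restrictions to hypersurfaces, Nonlinearity 26 (2013).
\bibitem{GZ} J. Galkowski and S. Zelditch, Lower bounds for Cauchy data on curves in a negatively curved surface, Israel J. Math. 244 (2021).
\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, Nodal domains of Maass forms I, Geom. Funct. Anal. 23 (2013).
\bibitem{Ho} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, Ann. of Math. 180 (2014).
\bibitem{Rez} A. Reznikov, Norms of geodesic restrictions for eigenfunctions on hyperbolic surfaces and representation theory, arXiv:math/0403437.
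\bibitem{dS} N. de Saxc\'e, A product theorem in simple Lie groups, Geom. Funct. Anal. 25 (2015).
\bibitem{ST} B. Solomyak and Y. Takahashi, Diophantine property of matrices and attractors of projective iterated function systems in $\mathbb{RP}^1$, Int. Math. Res. Not. (2021).
\bibitem{SBT} D. Sutter, M. Berta and M. Tomamichel, Multivariate trace inequalities, Comm. Math. Phys. 352 (2017).
\bibitem{Tao} T. Tao, Product set estimates for non-commutative groups, Combinatorica 28 (2008).
\bibitem{TZ} J. A. Toth and S. Zelditch, Quantum ergodic restriction theorems: manifolds without boundary, Geom. Funct. Anal. 23 (2013).
\bibitem{WX} X. Wu and X. Xiao, Uniform restriction lower bounds and nongeodesic common nodal curves in integrable systems, arXiv:2610.23836.
\bibitem{XZ} Y. Xi and C. Zhang, Improved critical eigenfunction restriction estimates on Riemannian surfaces with nonpositive curvature, Comm. Math. Phys. 350 (2017).
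\bibitem{Z} C. Zhang, Improved critical eigenfunction restriction estimates on Riemannian manifolds with constant negative curvature, J. Funct. Anal. 272 (2017).
\bibitem{Zw} M. Zworski, Semiclassical Analysis, Amer. Math. Soc., 2012.
\bibitem{pre} Nonexistence of invariant nodal line and improved $L^2$ restriction bounds for Neumann data on negatively curved surface, preprint, arXiv:2403.19188.
\end{thebibliography}
\end{document}
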